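\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=28mm]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}

\def\CM{\mathbb{C}}\def\RM{\mathbb{R}}\def\HM{\mathbb{H}}\def\ZM{\mathbb{Z}}
\def\AC{\mathcal{A}}\def\BC{\mathcal{B}}\def\EC{\mathcal{E}}\def\KC{\mathcal{K}}
\def\NC{\mathcal{N}}\def\OC{\mathcal{O}}\def\PC{\mathcal{P}}
\def\XC{\mathcal{X}}\def\YC{\mathcal{Y}}
\def\aG{\mathfrak{a}}\def\e{\varepsilon}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Isolated symplectic singularities of large volume}
\author{Claude}
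\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the isolated symplectic singularities of dimension $2n$ whose volume density is at least $Cn^{-2/3}$, where $C$ is an absolute constant. Up to a finite cover, they are smooth or are Hamiltonian reductions of a vector space by $\CM^\times$. This solves Beauville's classification problem in a range which contains non-homogeneous examples in every large dimension. No symmetry is assumed. The proof bounds the volume in terms of the curvature of the hyperk\"ahler cone metric at one point, and then recovers the vector space from the curvature.
\end{abstract}

\maketitle

\section{Introduction}

In the paper where he introduced symplectic singularities, Beauville asked whether the isolated ones with trivial local fundamental group can be classified~\cite[\S4]{Be}. For twenty years the only examples were closures $\overline{\OC}_{\min}^{\mathfrak g}$ of minimal nilpotent orbits. Bellamy, Bonnaf\'e, Fu, Juteau, Levy and Sommers~\cite{BBFJLS} then found an infinite family $\YC(d)$ in dimension $4$, and asked about higher dimensions. Namikawa~\cite{Na2} gave examples in every even dimension $2n\ge4$. If $p=(p_0,\dots,p_n)$ is a sequence of pairwise coprime positive integers, then
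\[
\XC(p)=\Bigl\{(z,w)\in\CM^{n+1}\times\CM^{n+1}~\Big|~\sum p_iz_iw_i=0\Bigr\}/\!\!/\CM^\times,
\qquad t\cdot(z_i,w_i)=(t^{p_i}z_i,t^{-p_i}w_i),
\]
has an isolated symplectic singularity with trivial local fundamental group. Its link is one of the $3$-Sasakian manifolds of Boyer, Galicki and Mann~\cite{BGM1}, and $\XC(1,\dots,1)=\overline{\OC}_{\min}^{\mathfrak{sl}_{n+1}}$. More examples appear in~\cite{Berry,BLSS}.

The known classification results assume extra structure: a smooth projective tangent cone~\cite{Be}, a torus of maximal rank~\cite{Bi}, or a symplectic resolution~\cite{LL}. The recent solution of the LeBrun--Salamon conjecture~\cite{OAI,HLW,Fu} treats cones over smooth contact Fano manifolds. The aim of this paper is a classification under a purely numerical hypothesis. It starts from the following result, which completes work of Namikawa--Odaka~\cite{NO} and Xu--Zhuang~\cite{XZ}; see also~\cite[\S2]{LL} for the grading.

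\begin{theo}[Odaka~\cite{Od}]\label{theo:odaka}
An isolated symplectic singularity $(\XC,x)$ of dimension $2n$ is locally analytically isomorphic to the vertex of a conical symplectic variety $Y$, such that $Y^\circ=Y\setminus\{0\}$ is the hyperk\"ahler cone over a compact $3$-Sasakian manifold $S$. The grading $\CM[Y]=\bigoplus_{k\ge0}\CM[Y]_k$ is given by the dilations of the cone.
\end{theo}

The {\it volume density} of $(\XC,x)$ is $\Theta(\XC,x)=\vol(S)/\vol(S^{4n-1})\in(0,1]$. It is an invariant of the singularity, because it equals the normalized volume divided by that of a smooth point~\cite{LX}. It can be read from the Hilbert series~\cite{MSY}:
\begin{equation}\label{eq:hilbert}
\sum_{k\ge0}\dim\CM[Y]_k\,e^{-\tau k}\sim\Theta(\XC,x)\,\tau^{-2n}\qquad(\tau\to0^+).
\end{equation}
For instance, the Molien--Weyl formula gives
\begin{equation}\label{eq:xp}
\Theta(\XC(p),0)=\frac1\pi\int_\RM\frac{dt}{\prod_{i}(1+p_i^2t^2)},
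\end{equation}
which lies between $1/(\sqrt\pi\,|p|)$ and $1/|p|$, where $|p|^2=\sum p_i^2$. Our main result is the following.

\begin{theo}\label{theo:main}
There is an absolute constant $C$ with the following property. Let $(\XC,x)$ be an isolated symplectic singularity of dimension $2n$ such that
\[
\Theta(\XC,x)\ge Cn^{-2/3}.
\]
Then $(\XC,x)$ is locally analytically isomorphic to the quotient of $(\CM^{2n},0)$, or of some $(\XC(p),0)$, by a finite group acting freely outside $0$.
\end{theo}

Conversely, $\XC(p)$ satisfies the hypothesis as soon as $\sum p_i^2\le n^{4/3}/\pi C^2$, and the number of such $p$ tends to infinity with $n$. The theorem does not settle all of Beauville's problem: it is empty in small dimension, and it says nothing about singularities of small volume. It has the following consequences.

\begin{coro}\label{coro:main}
Consider the isolated symplectic singularities which are not quotient singularities.
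\begin{itemize}
\item[(a)] If $n$ is large, those of dimension $2n$ have density at most $\binom{2n}{n}4^{-n}$, with equality only for $\overline{\OC}_{\min}^{\mathfrak{sl}_{n+1}}$.
\item[(b)] For every $\delta>0$, only finitely many of them, in all dimensions together, have density at least $\delta$.
\end{itemize}
\end{coro}

The curvature of $Y^\circ$ at a point is a quartic form $W$ in $2n$ variables, which is real for the quaternionic structure (see~\S\ref{sub:spinors}). Theorem~\ref{theo:main} is deduced from our second result, which recognizes $\XC(p)$ from this quartic.

\begin{theo}\label{theo:curvature}
Let $Y$ be as in Theorem~\ref{theo:odaka} and not flat. Assume that at each point of some non-empty open subset of $Y^\circ$ we can write
\begin{equation}\label{eq:shape}
W=cQ^2+QQ_0+W_0,\qquad Q_0\in\Sym^2L,\quad W_0\in\Sym^4L,
\end{equation}
where $c\in\RM$, the forms $Q$, $Q_0$, $W_0$ are real, $L$ is a quaternionic space of linear forms, and the quadratic form $Q$ has rank at least $1000(\dim L+1)$. Then $Y$ is the quotient of some $\XC(p)$ by a finite group acting freely outside $0$.
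\end{theo}

The link between the two theorems is Proposition~\ref{prop:volume}: each independent Hessian of $W$ of rank $\rho$ costs a factor $\rho^{-1/2}$ in the volume. To prove it we restrict regular functions to complexified twistor lines, the curves which also drive~\cite{OAI,HLW}. The closest earlier estimate is that of Semmelmann and Weingart~\cite{SW}, who bound the Hilbert polynomial of a quaternion-K\"ahler manifold by that of the flat model. Li and Miao~\cite{LM} bound volumes of K-semistable Fano manifolds by expanding along rational curves. Here we keep the first curvature correction to the flat model.

Theorem~\ref{theo:curvature} is a hyperk\"ahler version of Allendoerfer's principle~\cite{Al} that, in high rank, the Gauss equation implies the Codazzi and Ricci equations. The error terms $Q_0$ and $W_0$ are the main difficulty. We remove $W_0$ by showing that it would make the curvature blow up along a complete geodesic. This argument uses nullity foliations~\cite{CK,Fe} and a topological idea of Wood~\cite{Wo}.

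\medskip
\noindent{\bf Convention, notation.}
We fix $Y$ as in Theorem~\ref{theo:odaka}, with density $\Theta$, Levi-Civita connection $\nabla$, curvature $R$ and Euler field $\xi=r\partial_r$. Thus $\nabla\xi=\mathrm{id}$ and $R(\cdot,\cdot)\xi=0$. The metric is real analytic. Since $S$ is compact, {\it every geodesic of $Y^\circ$ which is not radial is defined for all time}.

The tangent bundle $T$ is a bundle of right $\HM$-modules. Its $\HM$-valued Hermitian form $(v,w)$ is $\HM$-linear in $w$, and $\perp$ refers to this form. The {\it collective rank} of a family of linear maps is the least rank of a non-trivial linear combination of them.

\section{Curvature and nullity}

\subsection{The curvature quartic}\label{sub:spinors}
We use Salamon's formalism~\cite{Sa}. Write $T\otimes\CM=H\otimes E$, where $H$ is trivial of rank $2$ and $E\simeq T^{1,0}$. The bundle $E$ has a symplectic form and a quaternionic structure $j$. So polynomial functions on a fibre of $E$ have a Poisson bracket $\{\,,\}$ and a conjugation $\bar F(u)=\overline{F(ju)}$. Real quadratic forms $Q$ on $E$ correspond to skew $\HM$-linear endomorphisms $a$ of $T$. We also write $Q$ for the $2$-form $\re(a\,\cdot,\cdot)$.

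Real quartic forms correspond to algebraic curvature tensors of hyperk\"ahler type. One such tensor is
\begin{equation}\label{eq:Ra}
R_a(v,w)u=av\,(aw,u)-aw\,(av,u)-2\re(av,w)\,au.
\end{equation}
The map $a\mapsto R_a$ is non-zero, quadratic and $\Sp(n)$-equivariant. We can therefore normalize the correspondence so that $R_a$ corresponds to $Q^2$.

Let $W$ be the quartic corresponding to $R$. The second Bianchi identity says that
\begin{equation}\label{eq:bianchi}
\nabla_{h\otimes e}W=\partial_eW_h
\end{equation}
for a quintic $W_h$ depending linearly on $h\in H$. Here $\partial_e$ is the derivative of a polynomial on $E$ in the direction $e$. Fix a basis $h_1,h_2$ of $H$.

\begin{lem}\label{lem:ricci}
Put $U_e=\nabla_{h_1\otimes e}W_{h_2}-\nabla_{h_2\otimes e}W_{h_1}$. Then $U_e=\gamma\{\partial_eW,W\}$ for a constant $\gamma\ne0$.
\end{lem}

\begin{proof}
The curvature $R(h_1\otimes e,h_2\otimes f)=-R(h_2\otimes e,h_1\otimes f)$ acts on polynomials as $\gamma\{\partial_e\partial_fW,\cdot\}$. Applying this to $W$ and using~\eqref{eq:bianchi} gives
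\[
\partial_fU_e+\partial_eU_f=2\gamma\{\partial_e\partial_fW,W\}.
\]
Evaluate at $u\in E$. For $e=f=u$ we get $U_u(u)=0$. Differentiating this identity in $u$ gives $(\partial_eU_f)(u)=-U_e(u)$ for $f=u$. The case $f=u$ now reads $4U_e(u)=4\gamma\{\partial_eW,W\}(u)$.
\end{proof}

The line $\xi\HM$ corresponds to a plane in $E$, along which $W$ is constant. Let $E_0$ be the orthogonal of this plane; it has dimension $2n-2$. Let $X_W:E_0\to E_0$ be the Hamiltonian vector field of $W$. We call its differential $A(u)\in\mathfrak{sp}(E_0)$ the {\it Hessian} of $W$ at $u$. It corresponds to the quadratic form $e\mapsto\partial_e^2W(u)$, and it depends quadratically on $u$.

\subsection{Focal points}\label{sub:focal}
We shall use the following situation twice. Let $\EC$ be a bundle of right $\HM$-modules on a manifold $\PC$, with an $\HM$-linear connection $D'$ of curvature $\Omega'$. Let $\xi$ be a section with $\Omega'\xi=0$, and put $\theta=D'\xi:T\PC\to\EC$. Assume that
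\[
\KC=\{z\in T\PC~|~\Omega'(z,\cdot)=0\}\qquad\text{and}\qquad
\NC=\{e\in\EC~|~\Omega'(\cdot,\cdot)e=0\}
\]
have constant rank. By the Bianchi identity, $\KC$ is integrable and $(\EC,D',\NC)$ is locally pulled back from the space of leaves. Fix a small piece $\Lambda$ of a leaf, and trivialize $\EC|_\Lambda$ by parallel transport. Then $\NC$ becomes a fixed subspace, and $\xi$ becomes a map $\Lambda\to\NC$ with differential $\theta$.

\begin{lem}\label{lem:focal}
Assume that $\Omega'\neq0$ and that $\theta$ induces an isomorphism $T\PC/\KC\to\EC/\NC$. Use it to regard $\Omega'$ as a $2$-form on $\EC/\NC$.
\begin{itemize}
\item[(a)] Along $\Lambda$ we have $\Omega'=\Phi\circ\xi$, for a rational function $\Phi$ on $\NC$.
\item[(b)] Let $x_0\in\xi(\Lambda)$ and $v_0\in\NC$. There is $q\in\HM$ such that $\Phi\bigl((1-t)x_0+t(v_0+x_0q)\bigr)$ has a pole at $t=1$.
\end{itemize}
\end{lem}

\begin{proof}
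Let $Z$ be the tangent space of the space of leaves at $\Lambda$, and let $\Omega_Z$ be the curvature there. As a $2$-form on $Z$ it has no kernel. For $x\in\NC$, let $\sigma(x):Z\to\EC/\NC$ be the covariant derivative, modulo $\NC$, of any section of $\NC$ through $x$. Then $\sigma$ is $\HM$-linear in $x$, and $\theta$ induces $\sigma(\xi)$. This gives~(a), with $\Phi(x)=\Omega_Z(\sigma(x)^{-1}\cdot,\sigma(x)^{-1}\cdot)$.

For~(b) we argue as in~\cite{Wo}. Identify $Z$ with $\EC/\NC\simeq\HM^d$ by $\sigma(x_0)$. Suppose that $\sigma(v_0+x_0q)$ is invertible for all $q\in\HM$. Taking $|q|$ large, we see that scalar multiplication $S^3\to\mathrm{GL}_\RM(\HM^d)$ is null-homotopic. But its stable class is $d$ times a generator of $\pi_3(\mathrm{SO})=\ZM$, and $d>0$. So some $\sigma(v_0+x_0q)$ has a kernel. If $\Phi$ stayed bounded as $t\to1$, the formula $\Omega_Z=\Phi(\sigma\cdot,\sigma\cdot)$ would give $\Omega_Z$ a kernel.
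\end{proof}

\begin{coro}\label{coro:nullity}
If $Y$ is not flat, then the map $E_0\to\Sym^3E_0^*$, $e\mapsto\partial_eW$, is injective on a dense open subset of $Y^\circ$.
\end{coro}

\begin{proof}
Take $(\EC,D')=(T,\nabla)$ on the dense open set where the kernel of $R$ has minimal rank. Here $\theta=\mathrm{id}$ and $\KC=\NC\supset\xi\HM$. We must show that $\NC=\xi\HM$. Otherwise choose $0\ne v_0\in\NC$ orthogonal to $x_0$. For small $t$, the line of Lemma~\ref{lem:focal}(b) is the image under $\xi$ of a geodesic which is not radial. Along this geodesic $|R|^2$ is analytic on all of $\RM$. Near $0$ it agrees with a rational function which has a pole at $1$, a contradiction.
\end{proof}

\section{Volume and curvature}

\subsection{Complexified twistor lines}
Fix a point $o\in Y^\circ$ and holomorphic coordinates centred at $o$. Let $V$ be the $(1,0)$-part of $J\xi$, and identify $E_o$ with $T^{1,0}_o=\CM V_o\oplus\CM\xi^{1,0}_o\oplus E_0$.

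\begin{lem}\label{lem:spray}
There are germs of curves $\Gamma_v(t)=tv+t^2G(v)+O(t^3)$, depending holomorphically on $v\in T_o^{1,0}$ near $V_o$, such that:
\begin{itemize}
\item[(a)] If $f\in\CM[Y]_k$, then $f(\Gamma_v(t))$ is a polynomial in $t$ of degree at most $k$.
\item[(b)] The cubic term of the Taylor series of $G$ at $V_o$ is a non-zero multiple of $X_W$.
\end{itemize}
\end{lem}

\begin{proof}
The fields $I\xi$, $J\xi$, $K\xi$ generate an action of $\Sp(1)$ on $Y^\circ$, and $V=\frac12(J\xi-iK\xi)$ is a root vector. A function $f\in\CM[Y]_k$ has weight $k$ and is killed by $\bar V$. So it generates an irreducible representation of dimension $k+1$, and $V^{k+1}f=0$.

Write $V=V(z,\bar z)$ and treat $w=\bar z$ as an independent variable. The identity $V^{k+1}f=0$ then holds for each holomorphic vector field $V(\cdot,w)$. Since $\nabla(J\xi)=J$, we have $\nabla^{1,0}V=0$, and $\nabla^{0,1}V$ is invertible. Hence $w\mapsto v=V(0,w)$ is a local isomorphism. Let $\Gamma_v$ be the integral curve of $V(\cdot,w)$ through $o$. This proves~(a).

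Let $\Pi_v$ be the symmetric bilinear map given by the Christoffel symbols of the K\"ahler metric at $(0,w)$. From $\nabla^{1,0}V=0$ we get $G(v)=-\frac12\Pi_v(v,v)$. The derivative of $\Pi$ with respect to $w$ is the curvature, which kills $V$. So $(\partial_e\Pi_v)(v,\cdot)=0$ for all $e$. Therefore $\partial_eG=-\Pi_v(e,v)$ and $\partial_f\partial_eG=-\Pi_v(e,f)$. One more derivative gives~(b).
\end{proof}

\subsection{The volume estimate}

\begin{prop}\label{prop:volume}
Let $A_b=A(u_b)$, for $1\le b\le m$, be Hessians of $W$ at one point of $Y^\circ$. Let $\rho_1\ge\dots\ge\rho_m\ge1$, and assume that $A_1,\dots,A_a$ have collective rank at least $\rho_a$ for each $a$. Then
\[
\Theta\le c_m(\rho_1\cdots\rho_m)^{-1/2},
\]
where $c_m$ depends only on $m$.
\end{prop}

\begin{proof}
Collective rank is lower semicontinuous, so we may assume that the $u_b$ are linearly independent (if $2n-2<m$, use $\Theta\le1$). Let $U$ be their span. Put $d_a=\lfloor\rho_a/c'_m\rfloor$ for a large constant $c'_m$. By induction on $m$, starting from $\Theta\le1$, we may assume that $d_m\ge1$. Let $I_1,\dots,I_m$ be disjoint sets with $|I_a|=d_a$.

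\medskip
\noindent$\bullet$ {\it First step: choice of coordinates.}
We construct vectors $v_i\in E_0$, independent modulo $U$, and linear forms $x_i$ on $E_0$, for $i\in\bigsqcup I_a$, such that:
\begin{itemize}
\item[--] each $x_i$ vanishes on $U$, on $X_W(U)$ and on all the $v_j$;
\item[--] $x_i(A_bv_j)=0$ for all $b$ if $i\ne j$;
\item[--] $x_i(A_bv_i)=\delta_{ab}$ if $i\in I_a$ and $b\le a$.
\end{itemize}
We use a standard fact: if $l$ linear maps $B_1,\dots,B_l$ have collective rank at least $l$, then $B_1v,\dots,B_lv$ are independent for general $v$. Indeed, if a combination $B$ kills a general $v$, then differentiating in $v$ shows that the image of $B$ lies in the span of the $B_iv$, which has dimension less than $l$.

Choose the pairs $(v_i,x_i)$ one at a time, first for $I_m$, then for $I_{m-1}$, and so on. For $i\in I_a$, the previous choices confine $v_i$ to a subspace $K$ and require $x_i$ to vanish on a subspace $F$, with $\operatorname{codim}K+\dim F=O_m(d_a)$. An eigenspace of an element of $\mathfrak{sp}(E_0)$ with non-zero eigenvalue is isotropic. So $\mathrm{id},A_1,\dots,A_a$ have collective rank at least $\min(\rho_a,n-1)\ge\rho_a/2$. If $c'_m$ is large, they still have collective rank at least $a+1$ as maps $K\to E_0/F$. The fact above then provides $v_i$ and $x_i$.

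Extend the $x_i$ by zero on $V_o$ and $\xi_o^{1,0}$. Complete $(u_b),(v_i)$ to a basis of their common kernel in $\CM\xi_o^{1,0}\oplus E_0$. We obtain linear coordinates $(t_0,s,y,z,x)$ on $T_o^{1,0}$, where $t_0$, $s_b$, $y_i$ are dual to $V_o$, $u_b$, $v_i$. If $\nu$ is the number of variables $z$, then
\begin{equation}\label{eq:count}
2n=1+m+2\textstyle\sum_a d_a+\nu.
\end{equation}
We use these as coordinates on $Y$ near $o$, and consider the curves $\Gamma_v$ with $v=(1,s,y,z,x)$. By subtracting a quadratic form from each coordinate $x_i$, we arrange that the $x$-components of $G(v)$ vanish to order $3$ at $V_o$.

\medskip
\noindent$\bullet$ {\it Second step: degeneration.}
Give $t_0,s,y,z,x$ the weights $8,10,11,12,23$. Replace $t$ by $\lambda^8t$ and $v$ by $(1,\lambda^2s,\lambda^3y,\lambda^4z,\lambda^{15}x)$. Divide each coordinate of $\Gamma_v(t)$ by $\lambda$ to the power of its weight. By Lemma~\ref{lem:spray}(b), the limit as $\lambda\to0$ is the curve
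\begin{equation}\label{eq:model}
t\longmapsto\bigl(t,\ ts,\ ty,\ tz,\ tx+t^2g(s,y)\bigr),\qquad
g_i(s,y)=\gamma'\sum_jx_i\Bigl(A\bigl(\textstyle\sum s_bu_b\bigr)v_j\Bigr)y_j,
\end{equation}
with $\gamma'\ne0$. Indeed, the terms cubic in $s$ are absent because $x_i$ kills $X_W(U)$. All other terms in the $x$-components have order at least $24$ in $\lambda$, and all corrections to the other components have order at least $16$.

Let $\AC_k$ be the space of polynomials whose restriction to every curve~\eqref{eq:model} has degree at most $k$ in $t$. By Lemma~\ref{lem:spray}(a), the part of lowest weight of the Taylor series of any $f\in\CM[Y]_{\le k}$ lies in $\AC_k$. Hence
\begin{equation}\label{eq:initial}
\dim\CM[Y]_{\le k}\le\dim\AC_k.
\end{equation}

\noindent$\bullet$ {\it Third step: a differential equation.}
Put $X=\sum g_i\,\partial/\partial x_i$. The space $\AC_k$ is graded by the four degrees
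\[
\deg+\deg_x,\qquad \deg_s+2\deg_x,\qquad\deg_y+\deg_x,\qquad\deg_z.
\]
A homogeneous element can be written $\varphi=\sum_{i=0}^ct_0^{c-i}\psi_i(s,y,z,x)$, with $\psi_0\ne0$ and $\deg\psi_i=\deg\psi_0+2i$. Its restriction to~\eqref{eq:model} is
\[
t^{c+\deg\psi_0}\,e^{tX}\Psi(t),\qquad\text{where }\Psi(t)=\sum_{i=0}^ct^i\psi_i.
\]
Put $l=k-\deg\psi_0$. Then $c\le l$, and $e^{tX}\Psi$ has degree at most $l-c$ in $t$. So $(\partial_t+X)^{l-c+1}\Psi=0$. Also $\partial_t^{c+1}\Psi=0$. As these operators commute, $X^{l+1}\Psi=0$, and in particular $X^{l+1}\psi_0=0$. Counting the leading terms $t_0^c\psi_0$ gives
\begin{equation}\label{eq:kernel}
\dim\AC_k\le\sum_{l=0}^k(l+1)\dim\bigl\{\psi\in\CM[s,y,z,x]_{k-l}~\big|~X^{l+1}\psi=0\bigr\}.
\end{equation}

\noindent$\bullet$ {\it Last step: counting solutions.}
The operator $X$ commutes with its derivatives in $s$. So $X^M\psi=0$ implies $X^{M+1}\partial_{s_b}\psi=0$. Suppose that $\psi$ in~\eqref{eq:kernel} has degree $\beta$ in $s$, and put $M=l+\beta+1$. Then the coefficient in $\CM[y,z,x]$ of each monomial in $s$ is killed by $X^M$, for every value of $s$.

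Put $X_b=\sum_{i\in I_b}y_i\,\partial/\partial x_i$. When $s$ is the $b$-th basis vector, $X$ is the sum of $\gamma'X_b$ and of multiples of $y_i\,\partial/\partial x_i$ with $i\in I_a$, $a<b$. Now give $x_i$ the weight $m+1-a$ for $i\in I_a$, and the other variables the weight $0$. The part of highest weight of each coefficient is killed by all of $X_1^M,\dots,X_m^M$.

The $X_b$ act on disjoint sets of variables, and $X_b$ is the nilpotent element of an $\mathfrak{sl}_2$ acting on $\CM^2\otimes\CM^{d_b}$. So the kernel of $X_b^M$ on forms of degree $j$ in these variables has dimension at most $M\mu_{d_b}(j)$, where
\[
\mu_d(j)=\binom{\lfloor j/2\rfloor+d-1}{d-1}\binom{\lceil j/2\rceil+d-1}{d-1}
\]
is the number of irreducible summands. We have
\[
\sum_j\mu_d(j)e^{-\tau j}\sim\binom{2d-2}{d-1}4^{1-d}\,\tau^{1-2d},
\qquad\binom{2d-2}{d-1}4^{1-d}\le d^{-1/2}.
\]
Moreover $\sum_{l,\beta}(l+1)(\beta+1)^{m-1}(l+\beta+1)^me^{-\tau(l+\beta)}=O_m(\tau^{-2m-2})$. By~\eqref{eq:count} and~\eqref{eq:kernel},
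\[
\limsup_{\tau\to0^+}\ \tau^{2n+1}\sum_k\dim\AC_k\,e^{-\tau k}=O_m\bigl((d_1\cdots d_m)^{-1/2}\bigr).
\]
By~\eqref{eq:hilbert} and~\eqref{eq:initial}, the left-hand side is at least $\Theta$.
\end{proof}

\subsection{The quartic of a singularity of large volume}

\begin{prop}\label{prop:shape}
There is an absolute constant $C$ such that, if $Y$ is not flat and $\Theta\ge Cn^{-2/3}$, then $Y$ satisfies the hypothesis of Theorem~\ref{theo:curvature}.
\end{prop}

\begin{proof}
Work at a point where Corollary~\ref{coro:nullity} applies. We use the following observation.

\begin{quotation}
\noindent{\bf Fact.} {\it A space of cubic forms whose Jacobian matrix has rank at most $\rho$ everywhere has dimension at most $\rho^3$.}
\end{quotation}

Indeed, a general subspace of dimension $\rho$ dominates the image of the map defined by these cubics. So restriction to it is injective, and $\binom{\rho+2}{3}\le\rho^3$.

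Fix a small absolute constant $\delta>0$, and put $\rho=\lfloor\delta n^{1/3}\rfloor$. We choose $C$ large in terms of $\delta$. Since $\Theta\le1$, this makes $n$ and $\rho$ large.

Any four Hessians have collective rank at most $\rho$. Otherwise Proposition~\ref{prop:volume} would give $\Theta\le c_4\delta^{-2}n^{-2/3}$. So a maximal family of Hessians with collective rank greater than $\rho$ has at most three members. On their common kernel $K$, every Hessian has rank at most $\rho$. The Fact, applied to the cubics $\partial_eW$ with $e\in K$, gives $\dim K\le\rho^3$. Hence some Hessian $A$ has rank at least $n/2$.

For every $u$, the pair $A,A(u)$ has collective rank at most $\rho$. Otherwise we would have $\Theta\le c_2(\delta/2)^{-1/2}n^{-2/3}$. So every Hessian is a multiple of $A$ up to a term of rank at most $\rho$. This applies to the conjugate $\bar A$, which is also a Hessian. Let $Q$ be a suitable one of the real quadratic forms $A+\bar A$ and $i(A-\bar A)$. Then $\rk Q\ge n/3$ and
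\begin{equation}\label{eq:hessian}
\partial_v^2W(u)=\alpha(u)Q(v)+B_u(v),\qquad\rk B_u\le2\rho.
\end{equation}
As $\rk Q>8\rho$, any linear relation between four Hessians also holds between the four values of $\alpha$. So $\alpha$ is a quadratic form on every plane, and hence on $E_0$. It is real, by uniqueness, and $B_u$ depends quadratically on $u$.

Choose a subspace $U$ of dimension $2\rho+1$ on which $Q$ is non-degenerate. The common kernel $K'$ of the $B_v$ with $v\in U$ has codimension $O(\rho^3)$. The left-hand side of~\eqref{eq:hessian} is symmetric in $u$ and $v$, so
\[
\alpha(v)Q(u)=\alpha(u)Q(v)+B_u(v)\qquad(u\in K',\ v\in U).
\]
If $Q(u)=0$, comparing ranks in $v$ gives $\alpha(u)=0$. So $\alpha$ is a multiple of $Q$ on $K'$. Taking real parts, we can write $\alpha=4cQ+2Q_0$ with $c\in\RM$ and with $Q_0$ real of rank $O(\rho^3)$.

Put $W_0=W-cQ^2-QQ_0$. On $\ker Q_0$, the Hessian of $W_0$ at $u$ differs from $B_u$ by a map of rank at most $1$. By the Fact, the cubics $\partial_eW_0$ with $e\in\ker Q_0$ span a space of dimension $O(\rho^3)$. So the quaternionic subspace $\{e~|~\partial_eQ_0=\partial_eW_0=0\}$ has codimension $O(\rho^3)=O(\delta^3n)$. Let $L$ be its annihilator. For small $\delta$ we have $\rk Q\ge1000(\dim L+1)$.
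\end{proof}

\section{Recovering the vector space}

In this section we prove Theorem~\ref{theo:curvature}. The possible data $(c,Q,Q_0,W_0,L)$ form a semi-algebraic family over the space of quartics. By semi-algebraic choice, we may take them to be analytic on a smaller open set $U$, which we shrink freely. Let $\aG$ be the ideal generated by $L$ in the polynomials on $E$. Let $\BC\subset T$ be the $\HM$-subbundle annihilated by $L$; it has quaternionic codimension $\frac12\dim L$. The bound on $\rk Q$ will serve to choose vectors satisfying a limited number of linear conditions.

\subsection{First order equations}

\begin{lem}\label{lem:c}
The function $c$ does not vanish identically.
\end{lem}

\begin{proof}
Suppose that $c=0$. Then $W\in\aG^2$, so $\nabla W\in\aG$. By~\eqref{eq:bianchi}, all partial derivatives of $W_h$ lie in $\aG$, so $W_h\in\aG^2$. Fix $e$. Let $\aG'$ be the ideal generated by $L$ and by the derivatives of a local frame of $L$ in the directions $H\otimes e$. It has at most $3\dim L$ linear generators, and $U_e\in\aG\aG'$. On the other hand
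\[
\{\partial_eW,W\}\equiv Q^2\{\partial_eQ_0,Q_0\}\pmod{\aG^2}.
\]
Since $Q\notin\aG'$, Lemma~\ref{lem:ricci} forces the linear form $\{\partial_eQ_0,Q_0\}$ to vanish. This holds for all $e$, so the skew endomorphism attached to $Q_0$ has square zero, and $Q_0=0$. Then $W\in\Sym^4L$, which contradicts Corollary~\ref{coro:nullity}.
\end{proof}

Completing the square and changing notation, we may assume that
\[
W=\e Q^2+W_0,\qquad\e=\pm1,\quad W_0\in\Sym^4L.
\]
The restriction $Q'$ of $Q$ to the annihilator of $L$ is irreducible. In particular:
\begin{equation}\label{eq:nzd}
\text{if $g$ has degree at most $2$ and $Qg\in\aG^3$, then $g=0$.}
\end{equation}
Let $a$ be the endomorphism of $T$ attached to $Q$.

\begin{lem}\label{lem:first}
There are a vector field $b$ and a positive function $N$ on $U$ such that:
\begin{itemize}
\item[(a)] $d\log\sqrt N=-\e\re(b,\cdot)$, and the $2$-form $F=2\e N^{-1/2}Q$ is closed.
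\item[(b)] $(\nabla_va)w=\e\bigl[\re(b,v)\,aw+av\,(b,w)-b\,(av,w)\bigr]+\chi(v)w$, where $\chi(v)$ is skew and $\HM$-linear, and $\chi(v)w=0$ if $v\in\BC$ or $w\in\BC$.
\item[(c)] $a\xi=0$ and $(b,\xi)=-\e$.
\end{itemize}
\end{lem}

\begin{proof}
By~\eqref{eq:bianchi}, all partial derivatives of $W_h$ lie in $(Q)+\aG^3$. We claim that
\begin{equation}\label{eq:quintic}
W_h\equiv Q^2\lambda_h+QC_h\pmod{\aG^4},\qquad\text{with $\lambda_h$ linear and $C_h\in\Sym^3L$.}
\end{equation}
Complete a basis of $L$ by variables $u'$, and grade polynomials by their degree in $L$. If an element of $(Q)+\aG^3$ lies in $\aG^i$ with $i\le2$, then its part of degree $i$ is divisible by $Q'$. Also, a non-constant form in $u'$ whose partial derivatives are all divisible by $Q'$ is divisible by $Q'^2$.

Apply these two remarks to the $u'$-derivatives of $W_h$. They allow us to remove its parts of degree $0$ and $1$ by subtracting some $Q^2\lambda_h$. They then show that the part of degree $2$ vanishes, as it is cubic in $u'$. Finally, the derivatives in the variables of $L$ show that the part of degree $3$ is divisible by $Q'$. This proves~\eqref{eq:quintic}.

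Now $\nabla W\equiv2\e Q\nabla Q$ modulo $\aG^3$. By~\eqref{eq:bianchi}, \eqref{eq:nzd} and~\eqref{eq:quintic},
\begin{equation}\label{eq:nablaQ}
\nabla_{h\otimes e}Q=\alpha_h(e)Q+2\alpha_h\partial_eQ+\tfrac\e2\partial_eC_h,\qquad\alpha_h=\tfrac\e2\lambda_h.
\end{equation}
Regard $\alpha$ as a $1$-form. Tensors in $H\otimes\Sym^3E$ have zero skew-symmetrization, and $2\alpha_h\partial_eQ=2\partial_e(\alpha_hQ)-2\alpha_h(e)Q$. So the second term of~\eqref{eq:nablaQ} contributes $-2\alpha\wedge Q$ to $dQ$, the third contributes nothing, and $dQ=-\alpha\wedge Q$. As $Q$ has high rank, $\alpha$ is real and closed. Writing $\alpha=-d\log\sqrt N=\e\re(b,\cdot)$ gives~(a).

The map $(y,z)\mapsto y(z,\cdot)-z(y,\cdot)$ is, up to a scalar, the projection $\Lambda^2(H\otimes E)\to\Sym^2E$. So the second term of~\eqref{eq:nablaQ} is a multiple of $\e[av(b,\cdot)-b(av,\cdot)]$. The skew-symmetrization of the latter is also $-2\alpha\wedge Q$, so the multiple is $1$. This gives~(b).

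If $\partial_eW=0$ then $Q\,\partial_eQ\in\aG^3$, so $\partial_eQ=0$ by~\eqref{eq:nzd}. Thus $a\xi=0$. Differentiating this along $v\in\BC$ gives $av+\e\,av(b,\xi)=0$, which proves~(c).
\end{proof}

\subsection{The ambient connection}
If $Y$ were a reduction of a flat space by a circle, the flat space would be $T$ plus the quaternionic line spanned by the direction of the circle. So we put $\EC=T\oplus\nu\HM$, an orthogonal sum with $(\nu,\nu)=\e$. We define a metric $\HM$-linear connection $D$ and a skew $\HM$-linear endomorphism $P$ of $\EC$ by
\begin{align*}
D_vw&=\nabla_vw-\e\nu\,(av,w),& D_v\nu&=av-\e\nu\im(b,v),\\
Pw&=\sqrt N\,\bigl(aw-\e\nu\,(b,w)\bigr),& P\nu&=\sqrt N\,(b+\nu\kappa).
\end{align*}
Here $\kappa:U\to\im\HM$ is still to be chosen. Note that $P\xi=\sqrt N\,\nu$. Let $R^D$ be the curvature of $D$, and put $\Omega=R^D+F\otimes P$. The Bianchi identity reads
\begin{equation}\label{eq:dOmega}
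d^D\Omega=F\wedge DP.
\end{equation}

\begin{prop}\label{prop:small}
We can choose $\kappa$, and an $\HM$-subbundle $\BC'\subset\BC$ of quaternionic codimension at most $7\dim L$ in $T$, so that:
\begin{itemize}
\item[(a)] $\Omega(\BC',\cdot)=0$ and $\Omega(\cdot,\cdot)\BC'=0$.
\item[(b)] For each $u\in T$ there is $u'\in T$ such that $D_uP=\Omega(u,u')$.
\end{itemize}
\end{prop}

\begin{proof}
By~\eqref{eq:Ra}, the block $T\to T$ of $\Omega$ is
\begin{equation}\label{eq:gauss}
\Omega_{TT}=R-\e R_a,
\end{equation}
which is the tensor attached to $W_0$. The $T$-component of $\Omega(v,w)\nu$ is
\[
(\nabla_va)w-(\nabla_wa)v-\e\bigl[av\im(b,w)-aw\im(b,v)\bigr]+2\e\re(av,w)\,b.
\]
By Lemma~\ref{lem:first}(b), this equals $\chi(v)w-\chi(w)v$. The block $T\to\nu\HM$ is determined by skewness. So these three blocks vanish when one argument lies in $\BC$, and their values kill $\BC$.

The last block is a $2$-form $\phi$ with values in $\im\HM$. Restrict~\eqref{eq:dOmega} to $\Lambda^3\BC$. The first three blocks contribute nothing, since they lie in the square of the ideal of forms vanishing on $\BC$. So the block $\nu\HM\to T$ of the identity gives, for $u,v,w\in\BC$,
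\[
au\,\phi(v,w)+av\,\phi(w,u)+aw\,\phi(u,v)=(F\wedge\beta)(u,v,w),
\]
where $\beta$ is a $T$-valued $1$-form. Suppose that $F(v,w)=0$. Choose $u\in\BC$ with $F(u,v)=F(u,w)=0$ and $au\notin av\HM+aw\HM$. Then $\phi(v,w)=0$. It follows that, on $\BC\times\BC$, the form $\phi$ is $F$ times an imaginary quaternion. Changing $\kappa$ changes $\phi$ by an arbitrary such term, so we can arrange that $\phi(\BC,\BC)=0$.

Let $\BC'$ be the largest $\HM$-subbundle of $\BC$ with $\phi(\BC',\cdot)=0$. This kernel is cut out in $\BC$ by at most $6\dim L$ real equations, which gives the bound on the codimension and proves~(a).

Given $u$, choose sections $v,w$ of $\BC'$ with $F(v,w)=1$ and $F(u,v)=F(u,w)=0$ at the given point. Evaluating~\eqref{eq:dOmega} on $(v,w,u)$ gives $D_uP=\Omega(u,[v,w])$.
\end{proof}

Let $\PC=U\times\RM$, with vertical vector field $\partial$ and a connection form $\eta$ such that $d\eta=F$. Identify $T$ with $\ker\eta$. Pull $\EC$ back to $\PC$, and put
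\[
D'=D+\eta\otimes P,\qquad\text{so that}\qquad\Omega'=\Omega-\eta\wedge DP.
\]
By Lemma~\ref{lem:first}(c), the form $\theta=D'\xi$ is the identity on $T$ and sends $\partial$ to $\sqrt N\,\nu$. So it identifies $T\PC$ with $T\oplus\nu\RM$. The definitions give
\[
D_vw-D_wv-[v,w]=-F(v,w)\sqrt N\,\nu\qquad\text{and}\qquad D_v(\sqrt N\,\nu)=Pv.
\]
These say that $d^{D'}\theta=0$. Hence $\Omega'\xi=0$ and $\Omega'\wedge\theta=0$. After shrinking $U$ we are in the situation of~\S\ref{sub:focal}. By Proposition~\ref{prop:small}, both $\KC$ and $\NC$ contain $\BC'$.

\begin{lem}\label{lem:leaf}
We have $\KC=\theta^{-1}(\NC)$ and $\NC+T=\EC$. The endomorphism $P$ is parallel along each leaf $\Lambda$ of $\KC$, and $\xi$ maps $\Lambda$ locally diffeomorphically onto an open subset of $\{x\in\NC~|~(x,Px)=0\}$.
\end{lem}

\begin{proof}
The inclusion $\theta(\KC)\subset\NC$ follows from $\Omega'\wedge\theta=0$. Conversely, let $\theta(z)\in\NC$. The same identity gives
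\[
\Omega'(z,v)\theta(w)=\Omega'(z,w)\theta(v)\qquad(v,w\in T\PC).
\]
So $\re(\Omega'(z,v)\theta(w),\theta(u))$ is symmetric in $v,w$ and skew in $w,u$, and hence zero. By $\HM$-linearity, each $\Omega'(z,v)$ kills $T$. Taking $w=\partial$, we conclude that $\Omega'(z,v)=0$ for all $v\in T$. If $z\notin T$, this means that $z\in\KC$. If $z\in T$, we also have $\Omega'(z,\partial)=D_zP=0$ by Proposition~\ref{prop:small}(b).

The bundle $\NC$ is parallel along $\KC$. For suitable sections $v,w$ of $\BC'$, the vector $D_vw\in\NC$ has the non-zero $\nu$-component $-\e(av,w)$. So $\NC+T=\EC$.

For $z\in\KC$ we have $D'_zP=\Omega'(z,\partial)=0$. Finally $(\xi,P\xi)=0$, and the differential of $x\mapsto(x,Px)$ at $\xi$ is $-2\sqrt N\im(\nu,\cdot)$. On $\NC$ it is onto $\im\HM$, and its kernel is $\theta(\KC)$.
\end{proof}

\subsection{Flatness}

\begin{prop}\label{prop:flat}
We have $\e=1$ and $\Omega'=0$.
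\end{prop}

\begin{proof}
Fix a point of $\PC$, and trivialize $\EC$ along the leaf through it. In this proof $a$, $b$, $\nu$, $N$, $\BC'$ and $x_0=\xi$ denote values at this point.

\medskip
\noindent$\bullet$ {\it First step: some geodesics.}
The skew-Hermitian form $(\cdot,a\,\cdot)$ has quaternionic rank at least $2$ on $\BC'\cap\{b,x_0\}^\perp$. So this space contains vectors $v_1,v_2$ with $(v_1,av_1)=i$, $(v_2,av_2)=-i$ and $(v_1,av_2)=0$. Put $v_0=v_1+v_2$. Then
\[
(v_0,av_0)=0,\qquad Pv_0=\sqrt N\,av_0,\qquad av_0\not\perp\BC'.
\]
For $q\in\HM$, put $q_t=1-t+tq$ and $x(t)=x_0q_t+tv_0$. We have
\[
Px(t)=\sqrt N\,(\nu q_t+t\,av_0),\qquad (x(t),Px(t))=(\dot x(t),Px(t))=0.
\]
By Lemma~\ref{lem:leaf}, for small $t$ this line is the image of a horizontal curve in the leaf. Its velocity is parallel, so it projects to a geodesic of $Y^\circ$. The geodesic is not radial, so it is defined for all $t$.

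Along the curve, the tangent space of $Y^\circ$ is $T_t=(Px(t))^\perp$. The function $N$ takes the value
\[
N_t=\e(Px(t),Px(t))=N\bigl(|q_t|^2+\e t^2|av_0|^2\bigr),
\]
and $a$ becomes the compression $a_t$ of $P/\sqrt{N_t}$ to $T_t$. By~\eqref{eq:gauss}, the curvature of $Y^\circ$ is
\begin{equation}\label{eq:Rt}
R_t=\e R_{a_t}+\bigl(\text{the compression of $\Omega'$ to $T_t$}\bigr).
\end{equation}

\noindent$\bullet$ {\it Second step: the sign.}
Suppose that $\e=-1$, and take $q=1$. The fixed subspace $\BC''=\BC'\cap(av_0)^\perp$ lies in $\NC\cap T_t$ for all $t$. So its vectors are $\nabla$-parallel along the geodesic. By~\eqref{eq:Rt}, the restriction of $R_t$ to $\BC''$ is a fixed non-zero tensor divided by $1-t^2|av_0|^2$. This has a real pole. But the components of $R$ in a parallel frame are analytic on all of $\RM$. So $\e=1$.

\medskip
\noindent$\bullet$ {\it Last step: the error term.}
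Suppose that $\Omega'\ne0$. By Lemma~\ref{lem:leaf}, we may apply Lemma~\ref{lem:focal}. Choose $q$ as in part~(b) of that lemma. The right-hand side of~\eqref{eq:Rt} is then a rational function of $t$, and we examine it at $t=1$.

Since $N_1>0$, the first term is bounded near $t=1$. The values of $\Omega'$ are skew and kill $\NC$, so $\Omega'$ is a $4$-linear form on $\EC/\NC$. This form has a pole at $t=1$. As $av_0\not\perp\BC'$, the vector $Px(1)$ is not orthogonal to $\NC$, so $T_1$ maps onto $\EC/\NC$. Hence the second term is unbounded. So the function $|R_t|^2$, which is analytic on $\RM$, agrees near $0$ with a rational function having a pole at $1$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorems~\ref{theo:curvature} and~\ref{theo:main}}
By Proposition~\ref{prop:flat} and Lemma~\ref{lem:leaf}, the bundle $\EC$ is flat with fibre $\HM^{n+1}$, and $P$ is a fixed element of $\mathfrak{sp}(n+1)$. The map $\xi$ identifies $\PC$ locally with the zero set $\{(x,Px)=0\}$ of the hyperk\"ahler moment map of $P$. It sends $\partial$ to $Px$, and it maps $T$ isometrically and $\HM$-linearly onto $(Px)^\perp$. So $U$ is locally the hyperk\"ahler quotient of $\HM^{n+1}$ by the flow of $P$.

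Let $\mathfrak t\ni P$ be a Cartan subalgebra of $\mathfrak{sp}(n+1)$. It acts on $U$ by triholomorphic Killing fields which commute with $\xi$. The kernel of this action is $\RM P$. Indeed, suppose that $B\in\mathfrak t$ satisfies $Bx=f(x)Px$ on $\PC$. Then $(B-fP)v=df(v)Px$ for $v\in T$. The left-hand side is $\HM$-linear in $v$, so both sides vanish. Thus $B-fP$ kills $T$, which contains $x$. It commutes with $P$, so it also kills $Px$, and $B=fP$.

We have found $n$ independent commuting Killing fields on $U$. By Nomizu's theorem~\cite{No}, local Killing fields on a simply connected analytic Riemannian manifold extend globally. The universal cover $\tilde S$ of $S$ is compact by Myers' theorem. So $\tilde S$ has an $n$-dimensional torus of $3$-Sasakian automorphisms.

By Bielawski's theorem~\cite{Bi}, a compact simply connected $3$-Sasakian manifold of dimension $4n-1$ with such a torus is a $3$-Sasakian quotient of a sphere by a torus. So the cone over $\tilde S$ is the toric hyperk\"ahler cone defined by vectors $w_1,\dots,w_l$ which generate $\ZM^n$. Its link is smooth if and only if any $n$ of the $w_i$ are independent and any $n-1$ of them are part of a basis of $\ZM^n$~\cite[\S4]{BD}.

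We now use the obstruction modulo $2$ of~\cite{BGM2}. If $l\ge n+2$, the relations modulo $2$ between $n+2$ of the $w_i$ contain a plane. One of the three non-zero relations in this plane involves at most $2(n+2)/3$ vectors. This is at most $n-1$, because the bound on $\rk Q$ forces $n\ge7$, and so it contradicts smoothness. Since $Y$ is not flat, $l=n+1$. Up to signs, the relation between the $w_i$ is $\sum p_iw_i=0$ with $p_i$ positive and pairwise coprime. So the cone over $\tilde S$ is $\XC(p)$, and $Y=\XC(p)/\pi_1(S)$. This proves Theorem~\ref{theo:curvature}.

If $Y$ is flat, then $S$ is a spherical space form and $Y=\CM^{2n}/\pi_1(S)$. Otherwise, Theorem~\ref{theo:main} follows from Proposition~\ref{prop:shape} and Theorem~\ref{theo:curvature}.\qed

\section{Complements}

\subsection{Proof of Corollary~\ref{coro:main}}
The integral~\eqref{eq:xp} is strictly decreasing in each $p_i$. For $p=(1,\dots,1)$ it equals $\binom{2n}{n}4^{-n}\sim(\pi n)^{-1/2}$, which exceeds $Cn^{-2/3}$ for large $n$. Passing to a quotient by a group acting freely on the link divides the density by its order. So~(a) follows from Theorem~\ref{theo:main}.

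By~(a), the singularities in~(b) have bounded dimension. It remains to treat a fixed $n$, which follows from known results. The Bishop--Gromov inequality on the Einstein orbifold $S/\Sp(1)$ shows that the stabilizers of the $\CM^\times$-action on $Y^\circ$ have order at most $2/\delta$. So $\OC(m)$ is an ample line bundle on the log Fano variety $\operatorname{Proj}\CM[Y]$, for some bounded $m$. By Koll\'ar's effective base point freeness~\cite{Ko}, we may assume that it is globally generated.

Then $\CM[Y]$ has a system of parameters of degree $m$. It is Cohen--Macaulay with negative $a$-invariant, so it is generated in degrees at most $2nm$. By Namikawa's theorem~\cite{Na1}, there are only finitely many conical symplectic varieties of given dimension with generators of bounded degree. This proves~(b).\qed

\subsection{Smaller volume}
The exponent $2/3$ in Theorem~\ref{theo:main} cannot be replaced by any number greater than $3/2$. Indeed, $\overline{\OC}_{\min}^{\mathfrak{so}_{n+3}}$ is the Hamiltonian reduction of $\CM^2\otimes\CM^{n+3}$ by $\mathrm{SL}_2$, and the Molien--Weyl formula shows that its density has order $n^{-3/2}$.

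Proposition~\ref{prop:volume} applies at every polynomial scale: if $\Theta\ge n^{-s}$, then any $m$ Hessians of $W$ have collective rank $O_m(n^{2s/m})$. What is missing is the analogue of Theorem~\ref{theo:curvature} for several quadratic forms of high rank.

\begin{quotation}
\noindent{\bf Question:} {\it Fix $s>0$ and let $n$ be large. Is every isolated symplectic singularity of dimension $2n$ and density at least $n^{-s}$ a finite quotient of a Hamiltonian reduction of a vector space by a group of rank at most one?}
\end{quotation}

\begin{thebibliography}{BBFJLS}

\bibitem[Al]{Al} C.~B.~Allendoerfer, {\it Rigidity for spaces of class greater than one}, Amer. J. Math. {\bf 61} (1939).

\bibitem[Bea]{Be} A.~Beauville, {\it Symplectic singularities}, Invent. Math. {\bf 139} (2000).

\bibitem[BBFJLS]{BBFJLS} G.~Bellamy, C.~Bonnaf\'e, B.~Fu, D.~Juteau, P.~Levy and E.~Sommers, {\it A new family of isolated symplectic singularities with trivial local fundamental group}, arXiv:2112.15494.

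\bibitem[Ber]{Berry} C.~Berry, {\it A new addition to the zoo of isolated symplectic singularities}, arXiv:2505.24524.

\bibitem[Bi]{Bi} R.~Bielawski, {\it Complete hyper-K\"ahler $4n$-manifolds with a local tri-Hamiltonian $\RM^n$-action}, Math. Ann. {\bf 314} (1999).

\bibitem[BD]{BD} R.~Bielawski and A.~Dancer, {\it The geometry and topology of toric hyperk\"ahler manifolds}, Comm. Anal. Geom. {\bf 8} (2000).

\bibitem[BLSS]{BLSS} A.~Bourget, Q.~Lamouret, S.~M.~Soys\"uren and M.~Sperling, {\it Classifying isolated symplectic singularities via 3d $\mathcal N=4$ Coulomb branches}, arXiv:2504.05373.

\bibitem[BGM1]{BGM1} C.~Boyer, K.~Galicki and B.~Mann, {\it The geometry and topology of $3$-Sasakian manifolds}, J. reine angew. Math. {\bf 455} (1994).

\bibitem[BGM2]{BGM2} C.~Boyer, K.~Galicki and B.~Mann, {\it A note on smooth toral reductions of spheres}, Manuscripta Math. {\bf 95} (1998).

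\bibitem[CK]{CK} S.-S.~Chern and N.~Kuiper, {\it Some theorems on the isometric imbedding of compact Riemann manifolds in Euclidean space}, Ann. of Math. {\bf 56} (1952).

\bibitem[Fe]{Fe} D.~Ferus, {\it Totally geodesic foliations}, Math. Ann. {\bf 188} (1970).

\bibitem[Fu]{Fu} B.~Fu, {\it The classification of Fano contact manifolds revisited}, arXiv:2611.01423.

\bibitem[HLW]{HLW} Z.~Hu, K.~Liu and X.~Wan, {\it Transverse rational curves and the LeBrun--Salamon conjecture}, arXiv:2610.10410.

\bibitem[Ko]{Ko} J.~Koll\'ar, {\it Effective base point freeness}, Math. Ann. {\bf 296} (1993).

\bibitem[LL]{LL} D.~Li and Y.~Li, {\it Isolated symplectic singularities admitting symplectic resolutions}, arXiv:2611.04630.

\bibitem[LM]{LM} C.~Li and M.~Miao, {\it On the volume of K-semistable Fano manifolds}, preprint (2025).

\bibitem[LX]{LX} C.~Li and C.~Xu, {\it Stability of valuations: higher rational rank}, Peking Math. J. {\bf 1} (2018).

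\bibitem[MSY]{MSY} D.~Martelli, J.~Sparks and S.-T.~Yau, {\it Sasaki--Einstein manifolds and volume minimisation}, Comm. Math. Phys. {\bf 280} (2008).

\bibitem[Na1]{Na1} Y.~Namikawa, {\it A finiteness theorem on symplectic singularities}, Compos. Math. {\bf 152} (2016).

\bibitem[Na2]{Na2} Y.~Namikawa, {\it A remark on isolated symplectic singularities with trivial local fundamental group}, arXiv:2309.13877.

\bibitem[NO]{NO} Y.~Namikawa and Y.~Odaka, {\it Canonical torus action on symplectic singularities}, arXiv:2503.15791.

\bibitem[No]{No} K.~Nomizu, {\it On local and global existence of Killing vector fields}, Ann. of Math. {\bf 72} (1960).

\bibitem[Od]{Od} Y.~Odaka, {\it Symplectic singularity as hyperK\"ahler cone}, arXiv:2610.35510.

\bibitem[OAI]{OAI} OpenAI, {\it Contact Fano manifolds and the LeBrun--Salamon conjecture}, preprint (2026).

\bibitem[Sa]{Sa} S.~Salamon, {\it Quaternionic K\"ahler manifolds}, Invent. Math. {\bf 67} (1982).

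\bibitem[SW]{SW} U.~Semmelmann and G.~Weingart, {\it An upper bound for a Hilbert polynomial on quaternionic K\"ahler manifolds}, J. Geom. Anal. {\bf 14} (2004).

\bibitem[Wo]{Wo} R.~M.~W.~Wood, {\it Quaternionic eigenvalues}, Bull. London Math. Soc. {\bf 17} (1985).

\bibitem[XZ]{XZ} C.~Xu and Z.~Zhuang, {\it Stable degeneration, non-degenerate forms, and Kaledin's conjecture}, with an appendix by H.~Guenancia, arXiv:2606.02401.

\end{thebibliography}

\end{document}
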